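# Ulam's conjecture fails for smooth Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ Anosov diffeomorphism of $\mathbb T^4$ for which Ulam's method on the standard cubic grids does not converge to the SRB measure, even along dyadic grids. This answers negatively a question left open by Blank, Keller and Liverani. For uniform rectangular grids we give an explicit real-analytic example. We also disprove the original $L^1$ form of Ulam's conjecture with a uniquely ergodic $C^\infty$ circle diffeomorphism. The constructions rest on an idea from Guihéneuf's work on round-off discretizations: one map can resonate with infinitely many grids.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. The *standard grid of type* $(N_1,\dots,N_d)$ is the partition of $\mathbb T^d$ into the cells $\prod_i[j_i/N_i,(j_i+1)/N_i)$. A *grid* is any translate of a standard grid.

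Given a map $f$ and a grid, Ulam [U] considered the stochastic matrix indexed by the cells,
$$P_{QR}=\frac{\operatorname{Leb}(Q\cap f^{-1}R)}{\operatorname{Leb}(Q)}.$$
An *Ulam measure* is a probability measure that is uniform on each cell and whose cell masses form a stationary vector of $P$. Its density is an *Ulam density*. Equivalently, an Ulam measure is a stationary law of the following Markov chain: apply $f$, then jump to a uniformly chosen point of the cell reached.

Ulam's conjecture has two standard forms.

* **The $L^1$ form** [U, Li]. If a one-dimensional map has an invariant probability density, then the Ulam densities converge in $L^1$ to an invariant density as the mesh tends to $0$.
* **The SRB form** (see [BK, §3.4]). The Ulam measures converge weakly to the Sinai–Ruelle–Bowen (SRB) measure.

### Previous results

Li [Li] proved the conjecture for piecewise $C^2$ interval maps with $\inf|f'|>2$. Blank and Keller [BK] treated piecewise expanding maps with smaller slopes. Ding and Zhou [DZ] treated a class of multidimensional piecewise expanding maps, and Murray [Mu] a class of maps with a neutral fixed point.

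For Anosov diffeomorphisms, the known convergence theorems use special partitions or change the scheme. Froyland [Fr] uses Markov partitions. Dellnitz and Junge [DJ] and Blank, Keller and Liverani [BKL] add noise on a scale much larger than the cells. Crimmins and Froyland [CF] use Fourier projections.

There are two main negative results. Blank [Bl, Lemma 4.13] showed that weak convergence fails for a discontinuous interval map whose only invariant measure is a Dirac mass at a discontinuity. In [BKL], the Ulam matrices of certain toral automorphisms are shown to have spurious eigenvalues. In those examples the SRB measure is Lebesgue measure, which Ulam's method reproduces exactly. The authors, who study smooth Anosov maps of tori, write:

> What is still possible is that the leading eigenfunction – the SRB measure – may be stable for the class of maps we consider.

To our knowledge, no counterexample was known among Anosov diffeomorphisms, and none to the $L^1$ form among smooth transitive maps.

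### New results

**Theorem A.** *Let $d=4$ or $d\ge6$. There is a $C^\infty$ Anosov diffeomorphism $f$ of $\mathbb T^d$ with the following property. For every integer $r\ge2$, there is an infinite sequence of powers $N$ of $r$ along which the Ulam measures of $f$ on the standard grids of type $(N,\dots,N)$ do not accumulate at the SRB measure.*

On $\mathbb T^4$, this map is smoothly conjugate to an explicit one. Let
$$M=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \tau=\frac{1+\sqrt5}2,\qquad v=(1,-\tau),\qquad v'=(1,\tau^{-1}),$$
so that $Mv=\tau^{-2}v$ and $Mv'=\tau^2v'$. The first row $(a_m,b_m)$ of $M^m$ consists of the Fibonacci numbers
$$a_m=\frac{\tau^{2m+1}+\tau^{-2m-1}}{\sqrt5},\qquad b_m=\frac{\tau^{2m}-\tau^{-2m}}{\sqrt5}.\tag{1}$$

Grids on $\mathbb T^4$ always refer to the coordinates $z=(z_1,\dots,z_4)$. We also use the linear coordinates $(x,y)\in\mathbb T^2\times\mathbb T^2$ given by
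$$x=(2z_1+z_3,\ 2z_2+z_4),\qquad y=(z_1+z_3,\ z_2+z_4).$$
Thus $(z_1,z_2)=x-y$ and $(z_3,z_4)=2y-x$. For an integer $p\ge1$, define
$$F_p(x,y)=\big(\Phi(M^{-p}x),\ M^py\big),\qquad \Phi(x)=x+\frac{\sin 2\pi x_1}{4\pi}\,v .$$
This is a real-analytic Anosov diffeomorphism (§2). Let $\mu_p$ be its SRB measure, and put
$$\mathbf N_m=(3a_m,\,3b_m,\,2a_m,\,2b_m).$$

**Theorem B.** *Let $p$ be sufficiently large. For every $n\ge3$, every grid of type $\mathbf N_{pn}$, and every Ulam measure $\mu$ of $F_p$ on that grid,*
$$\max\left\{\Big|\int e(x_1)\,d(\mu-\mu_p)\Big|,\ \Big|\int e(y_1)\,d(\mu-\mu_p)\Big|\right\}\ge\frac1{250}.$$

The cells of these grids have aspect ratio at most $3$. Since the theorem covers all translates, shifting the grid at random does not restore convergence.

**Theorem C.** *There is a minimal $C^\infty$ circle diffeomorphism whose unique invariant probability measure has a density $\rho$, positive almost everywhere, and whose Ulam densities $u_N$ on the standard $N$-cell grids satisfy*
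$$\limsup_{j\to\infty}\|u_{2^j}-\rho\|_{L^1}=2.$$

The value $2$ is the largest possible distance between probability densities.

We do not settle the Anosov case in dimensions $2$, $3$ and $5$; the approximation results of [BKL] concern dimension $2$. We make no claim about generic Anosov maps.

### The idea

Guihéneuf [G] studies the deterministic scheme that rounds $f(x)$ to the nearest grid point. He explicitly leaves stochastic schemes aside. We take three ideas from his work.

1. A discretization can miss the physical measure because the map resonates with the grid. Baire's theorem makes such a resonance recur for infinitely many grids.
2. At the scale of the grid a smooth map is affine, so rounding can be analysed by equidistribution on an auxiliary torus.
3. A small perturbation or conjugation can place periodic orbits on the grid.

The special role of Fibonacci grids for cat maps goes back to Dyson and Falk [DF].

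Guihéneuf creates resonances by $C^0$ or $C^1$ perturbations, which are not available to us. Ours is arithmetic. Take $m=pn$ and set
$$S=(M^mx)_1,\qquad Y=(M^my)_1 .$$
The phase $S$ approximately records the value of $x_1$ at $n$ steps in the past. The phase $Y$ predicts $y_1$ at $n$ steps in the future. Their sum is
$$S+Y=3a_mz_1+3b_mz_2+2a_mz_3+2b_mz_4,$$
which is periodic with respect to a grid of type $\mathbf N_m$. Averaging over cells therefore transfers a bias in the past of $x$ to the future of $y$. Under the SRB measure, however, $x_1$ is biased and $y_1$ is uniform.

### Standard facts used

Every Anosov diffeomorphism of a torus is transitive [Ma]. A transitive $C^2$ Anosov diffeomorphism has a unique SRB measure, which is the limit of the empirical measures of Lebesgue-almost every point [Bo]. In particular, it is the Cesàro limit of the push-forwards of Lebesgue measure.

A $C^2$ circle diffeomorphism with irrational rotation number is minimal and uniquely ergodic (Denjoy). Its invariant measurable sets have Lebesgue measure $0$ or $1$ (Herman, Katok). See [KH, Chapters 11–12].

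## 2. The maps $F_p$ and their SRB measures

Put
$$\lambda=\tau^{2p},\qquad \theta(s)=s+\frac{\sin2\pi s}{4\pi},\qquad g=\Phi\circ M^{-p}.$$
Then $\frac12\le\theta'\le\frac32$ and $|\theta''/\theta'|\le2\pi$. The first coordinate of $\Phi(x)$ is $\theta(x_1)$, and the second is $x_2$ plus a function of $x_1$. Hence $\Phi$ is a diffeomorphism, with
$$D\Phi(x)\,v=\theta'(x_1)\,v,\qquad \det D\Phi(x)=\theta'(x_1).$$

In the basis $(v,v')$, the matrix $Dg$ is triangular, with diagonal entries $\lambda\theta'\ge\tau^2/2>1$ and $\lambda^{-1}<1$. So $\mathbb Rv$ is uniformly expanded and the quotient by it is uniformly contracted. The usual graph transform gives an invariant contracted complement. Thus $g$ and $F_p=g\times M^p$ are Anosov.

**Lemma 1.** *Under $\mu_p$, each of $y_1,z_1,\dots,z_4$ is uniformly distributed. For all large $p$,*
$$\Big|\int e(x_1)\,d\mu_p\Big|>0.24 .$$

*Proof.* We have $(F_p^n)_*\operatorname{Leb}=g^n_*\operatorname{Leb}\times\operatorname{Leb}$. So under $\mu_p$, the variable $y$ is uniform and independent of $x$. This gives the first assertion.

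Let $\rho_n$ be the density of $(M^{-p}g^n)_*\operatorname{Leb}$. Then $\rho_0=1$ and
$$\rho_{n+1}(M^{-p}\Phi(x))=\rho_n(x)/\theta'(x_1).$$
Take logarithms and differentiate along $v$. The numbers $K_n=\|\partial_v\log\rho_n\|_\infty$ satisfy $K_{n+1}\le\frac2\lambda(K_n+2\pi)$. Hence $K_n\le K:=4\pi/(\lambda-2)$ for all $n$.

The marginal density $r_n(s)=\int\rho_n(s,t)\,dt$ satisfies $r_n'(s)=\int\partial_v\rho_n(s,t)\,dt$. So $|r_n'|\le Kr_n$, and therefore $|r_n-1|\le e^K-1$.

The law of $x_1$ under $g^{n+1}_*\operatorname{Leb}$ is $\theta_*(r_n\,ds)$. Taking Cesàro limits, $\int e(x_1)\,d\mu_p$ is within $e^K-1$ of
$$\int_0^1e(\theta(s))\,ds=-J_1(\tfrac12),$$
where $J_1$ is the Bessel function. Its alternating series gives $J_1(\frac12)>\frac14-\frac1{128}>0.242$. Finally, $K\to0$ as $p\to\infty$. ∎

## 3. Averaging over a resonant grid

Fix a grid of type $\mathbf N_m$ and a vertex $o$ of it. Let $\Pi$ denote averaging over its cells, acting on functions and, dually, on measures. Write $F=F_p$.

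Define $W:\mathbb T^4\to\mathbb T^4$ by
$$W(z)=\big(a_m(z_1-o_1),\ b_m(z_2-o_2),\ a_m(z_3-o_3),\ b_m(z_4-o_4)\big).$$
It maps each cell affinely onto a cell of the standard grid of type $(q_1,\dots,q_4)=(3,3,2,2)$. With $\mathbf 1=(1,1,1,1)$ and $\sigma=(2,2,1,1)$, the phases $Y=(M^my)_1$ and $S=(M^mx)_1$ satisfy
$$Y=Y(o)+\mathbf 1\cdot W,\qquad S=S(o)+\sigma\cdot W.\tag{2}$$

Let $G$ be the function obtained by averaging $w\mapsto e(\mathbf 1\cdot w)$ over the cells of the $(3,3,2,2)$ grid. It is a fixed step function with $|G|\le1$, and
$$\Pi\, e(Y)=e(Y(o))\;G\circ W.\tag{3}$$

We compute its Fourier coefficients. Let $D(t)=\int_0^1e(ts)\,ds$. Averaging $e(w)$ over the intervals $[j/q,(j+1)/q)$ gives a function whose $k$-th coefficient vanishes unless $k\equiv1\pmod q$. In that case the coefficient is
$$D(1/q)\,\overline{D(k/q)}=|D(1/q)|^2/k .$$
Now $|D(1/3)|^2=27/(4\pi^2)$ and $|D(1/2)|^2=4/\pi^2$. Therefore
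$$\widehat G(k)=\frac{729}{\pi^8\,k_1k_2k_3k_4}\qquad\text{if }k_i\equiv1\pmod{q_i}\text{ for all }i,$$
and $\widehat G(k)=0$ otherwise.

For $k=j\sigma$, these congruences say that $j\equiv-1\pmod 6$. So the part of the Fourier series of $G$ supported on $\mathbb Z\sigma$ is $\Psi(\sigma\cdot w)$, where
$$\Psi(s)=\kappa\sum_{j\equiv-1\ (\mathrm{mod}\ 6)}\frac{e(js)}{j^4},\qquad \kappa=\frac{729}{4\pi^8}\in(0.0192,\ 0.0193).$$
Clearly $|\Psi|\le1$ and $|\Psi'|\le1$. The sum of $j^{-4}$ over odd $j\ge5$ is $\frac{\pi^4}{96}-1-\frac1{81}<0.003$, so
$$|\Psi(s)-\kappa\,e(-s)|\le0.003\,\kappa .\tag{4}$$

The next lemma says that, on the image of a cell, the rest of the Fourier series averages out.

**Lemma 2.** *There are numbers $\varepsilon_p$, tending to $0$ as $p\to\infty$, such that for every $m\ge3p$, every grid of type $\mathbf N_m$ and every cell $Q$,*
$$\left|\frac1{\operatorname{Leb}(Q)}\int_Q\Big[G\big(W(Fz)\big)-\Psi\big(\sigma\cdot W(Fz)\big)\Big]dz\right|\le\varepsilon_p .$$

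*Proof.* Take any sequence of such data with $p\to\infty$. Pass to a subsequence along which the law of $W(Fz)$, for $z$ uniform in $Q$, converges weakly to a measure $\nu$. It suffices to show that the left side tends to $0$ along this subsequence.

*Step 1: $\widehat\nu(k)=0$ for $k\in\mathbb Z^4\setminus\mathbb Z\sigma$.* Up to an additive constant,
$$k\cdot W=\alpha_1a_mx_1+\alpha_2b_mx_2+\beta_1a_my_1+\beta_2b_my_2,$$
where $\alpha=(k_1-k_3,\ k_2-k_4)$ and $\beta=(2k_3-k_1,\ 2k_4-k_2)$.

Let $\chi$ be a real lift of $k\cdot W\circ F$ on $Q$. Since $b_m/a_m\to\tau^{-1}$, the derivatives of $\chi$ in the $(x,y)$-directions $(v,0)$ and $(0,v')$ are
$$\lambda\theta'a_m\big(\alpha_1-\alpha_2+o(1)\big)\qquad\text{and}\qquad\lambda a_m\big(\beta_1+\tau^{-2}\beta_2+o(1)\big).$$
As $\tau^{-2}$ is irrational, both leading coefficients vanish only if $\alpha_1=\alpha_2$ and $\beta=0$. These conditions mean exactly that $k\in\mathbb Z\sigma$.

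So for $k\notin\mathbb Z\sigma$ and large $p$, there is an index $i$ with $|\partial\chi/\partial z_i|\ge c_k\lambda a_m$ at the centre of $Q$. Here $c_k>0$ depends only on $k$.

The sides of $Q$ lie between $1/(3a_m)$ and $1/a_m$, and the second derivatives of $\chi$ are $O_k(\lambda^2a_m)$. Hence on $Q$, the function $\chi$ differs from its affine approximation $\chi_0$ at the centre by $O_k(\lambda^2/a_m)$. This is $O_k(1/\lambda)$, because $m\ge3p$. Integrating first in $z_i$ shows that the average of $e(\chi_0)$ over $Q$ is also $O_k(1/\lambda)$. Step 1 follows.

*Step 2: conclusion.* By Step 1, $\nu$ is invariant under translation by the subtorus $H=\{w:\sigma\cdot w=0\}$. Each coordinate $w_i$ is uniformly distributed on each coset of $H$.

The discontinuities of $G$ lie in finitely many sets $\{w_i=\text{const}\}$. They are therefore null in every coset, and null for $\nu$. Consequently, the averages of $G\circ W\circ F$ over $Q$ converge to
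$$\int G\,d\nu=\int\overline G\,d\nu,\qquad\text{where}\quad\overline G(w)=\int_HG(w+h)\,dh .$$
By dominated convergence, $\overline G$ is continuous. Its Fourier coefficients agree with those of $G$ on $\mathbb Z\sigma$ and vanish elsewhere. So $\overline G(w)=\Psi(\sigma\cdot w)$ for every $w$. Since $\Psi$ is continuous, the averages of $\Psi(\sigma\cdot W\circ F)$ have the same limit. ∎

## 4. The key inequality and the proof of Theorem B

We allow a process that only approximates Ulam's chain, as this is needed in §5. For a signed measure $\nu$, let $\|\nu\|=\sup_{|\phi|\le1}|\int\phi\,d\nu|$.

**Proposition 3.** *Let $m=pn$ with $n\ge3$, let $L\ge1$, and let $\Pi$ be averaging over a grid of type $\mathbf N_m$. Let $(z^t)_{t\ge0}$ be a stationary process in $\mathbb T^4$, with marginal law $\mu$, such that almost surely*
$$z^t=F(z^{t-1})+\zeta^t,\qquad \zeta^t\in\mathbb R^4,\quad|\zeta^t|_\infty\le L/a_m .$$
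*Put $\Delta=\|\mu-\Pi F_*\mu\|$. Then*
$$\Big|\int e(y_1)\,d\mu\Big|\ \ge\ \kappa\Big(\Big|\int e(x_1)\,d\mu\Big|-0.003\Big)-3\Delta-\varepsilon_p-\frac{45L}{\lambda-1}.\tag{5}$$

*Proof.* In the coordinates $(x,y)$,
$$x^t=g(x^{t-1})+\xi^t,\qquad y^t=M^py^{t-1}+\eta^t,\qquad|\xi^t|_\infty,\ |\eta^t|_\infty\le3L/a_m .$$
By (1), $(a_j+b_j)/a_m\le2\tau^{2(j-m)}$ for $j\ge0$. Hence
$$|(M^{pk}u)_1|\le6L\,\lambda^{k-n}\qquad\text{if }k\ge0\text{ and }|u|_\infty\le3L/a_m .\tag{6}$$

*The future.* Modulo $1$,
$$y^n_1=Y(z^0)+\sum_{t=1}^n\big(M^{p(n-t)}\eta^t\big)_1 .$$
By (6), the sum has modulus at most $6L/(\lambda-1)$. Stationarity gives
$$\Big|\int e(y_1)\,d\mu-\int e(Y)\,d\mu\Big|\le\frac{12\pi L}{\lambda-1}.\tag{7}$$

*The past.* We have $g(x^{t-1})=M^{-p}x^{t-1}+\phi_tv$ with $|\phi_t|\le1$. Since $M^{pt}v=\lambda^{-t}v$, it follows that, modulo $1$,
$$\big(M^{pt}g(x^{t-1})\big)_1=\big(M^{p(t-1)}x^{t-1}\big)_1+\lambda^{-t}\phi_t .$$
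Iterating this identity gives
$$S(Fz^{n-1})=x^0_1+\sum_{t=1}^n\lambda^{-t}\phi_t+\sum_{t=1}^{n-1}(M^{pt}\xi^t)_1 .$$
The last error $\xi^n$ does not occur. By (6), the two sums together have modulus at most $7L/(\lambda-1)$. Using (2), stationarity and $|\Psi'|\le1$, we get
$$\Big|\int\Psi(\sigma\cdot W\circ F)\,d\mu-\int\Psi\big(x_1-S(o)\big)\,d\mu\Big|\le\frac{7L}{\lambda-1}.\tag{8}$$

*The coupling.* Let $\bar\mu=\Pi F_*\mu$. By (3),
$$\Big|\int e(Y)\,d\bar\mu\Big|=\Big|\int G\circ W\circ F\,d\mu\Big| .$$
The measure $\bar\mu$ is a convex combination of uniform measures on cells, so Lemma 2 applies to it. Each exchange of $\mu$ and $\bar\mu$ costs at most $\Delta$. Therefore
$$\begin{aligned}
\Big|\int e(Y)\,d\mu\Big|&\ge\Big|\int G\circ W\circ F\,d\bar\mu\Big|-2\Delta\\
&\ge\Big|\int\Psi(\sigma\cdot W\circ F)\,d\mu\Big|-3\Delta-\varepsilon_p .
\end{aligned}\tag{9}$$

Finally, (4) gives
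$$\Big|\int\Psi\big(x_1-S(o)\big)\,d\mu\Big|\ge\kappa\Big(\Big|\int e(x_1)\,d\mu\Big|-0.003\Big).$$
Combine this with (7), (8) and (9), and use $12\pi+7<45$. ∎

**Proof of Theorem B.** Take $p$ so large that Lemma 1 applies and $\varepsilon_p+45/(\lambda-1)<0.0004$. Ulam's chain, started from $\mu$, satisfies the hypotheses of Proposition 3 with $L=1$ and $\Delta=0$.

Suppose both differences in the theorem are less than $0.004$. Lemma 1 then gives $|\int e(x_1)\,d\mu|>0.236$ and $|\int e(y_1)\,d\mu|<0.004$. But (5) gives
$$\Big|\int e(y_1)\,d\mu\Big|>0.0192\cdot0.233-0.0004>0.004,$$
a contradiction. ∎

## 5. Cubic grids: proof of Theorem A

We find a single change of coordinates that makes infinitely many cubic grids almost coincide with resonant grids on most of the torus. By (1),
$$\mathbf N_m=\tau^{2m}\omega+o(1)\quad\text{as }m\to\infty,\qquad\omega=\tfrac1{\sqrt5}(3\tau,\,3,\,2\tau,\,2).\tag{10}$$

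**Lemma 4.** *There is $c\in(\frac14,\frac13)$ with the following property. For all integers $r\ge2$ and $p\ge1$, there is a sequence of pairs $(j,n)$, with $j,n\to\infty$, along which $cr^j-\tau^{2pn}\to0$.*

*Proof.* For fixed $r,p,k$, consider the set of $c>0$ such that $|cr^j-\tau^{2pn}|<1/k$ for some $j,n\ge k$. It is open, and it contains all the numbers $\tau^{2pn}r^{-j}$ with $j,n\ge k$.

No positive power of $\tau$ is rational, so $\log\tau/\log r$ is irrational. These numbers are therefore dense in $(0,\infty)$. Apply Baire's theorem to the intersection over $r,p,k$. ∎

**The map.** Fix such a $c$ and put $\gamma=10^{-5}$. Since $c\,\omega_i<1$, there are $C^\infty$ circle diffeomorphisms $\psi_i$ with
$$\psi_i(t)=c\,\omega_i\,t\qquad\text{for }0\le t\le1-\gamma .$$
Let $\psi=\psi_1\times\dots\times\psi_4$, and let $L\ge1$ be a Lipschitz constant of $\psi^{-1}$ for the sup norm. These choices do not depend on $p$.

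Now fix $p$ so large that Lemma 1 applies and
$$\varepsilon_p+\frac{45L}{\lambda-1}<10^{-3}.$$
Set $f=\psi\circ F_p\circ\psi^{-1}$. This is a $C^\infty$ Anosov diffeomorphism with SRB measure $\psi_*\mu_p$.

**The pulled-back chain.** Fix $r\ge2$. Take $(j,n)$ along the sequence of Lemma 4, and put $N=r^j$ and $m=pn$. All limits below are along this sequence, and implied constants may depend on $\psi$ and $p$.

Let $\mu$ be the image under $\psi^{-1}$ of an Ulam measure of $f$ on the standard $(N,N,N,N)$ grid. We must show that $\mu$ does not accumulate at $\mu_p$.

The measure $\mu$ is stationary for the following chain: apply $F$, and then jump from the resulting point $z$ according to a law $\widetilde U_z$. Here $\widetilde U_z$ is the image under $\psi^{-1}$ of the uniform law on the cubic cell containing $\psi(z)$. Each jump has size at most $L/N$, which is at most $L/a_m$ for large $N$.

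Let $U_z$ be the uniform law on the cell containing $z$ in the standard grid of type $\mathbf N_m=(N_1,\dots,N_4)$. With $\nu=F_*\mu$, we have
$$\Delta=\|\mu-\Pi\nu\|\le\int\|\widetilde U_z-U_z\|\,d\nu(z).$$

**Comparing the grids.** By (10) and Lemma 4,
$$\delta:=\max_i|c\,\omega_iN-N_i|\longrightarrow0 .$$
In the $i$-th coordinate, the endpoints of the pulled-back cells that lie in $[0,1-\gamma]$ are the points $l/(c\,\omega_iN)$ with $l$ an integer. Each is within $\delta/N_i$ of $l/N_i$. Define the closed sets
$$\begin{aligned}
B_1&=\{z:\ z_i\in[1-2\gamma,1]\text{ for some }i\},\\
B_2&=\{z:\ \operatorname{dist}(z_i,N_i^{-1}\mathbb Z)\le\delta/N_i\text{ for some }i\}.
\end{aligned}$$
For large $N$ and $z\notin B_1\cup B_2$, both $\widetilde U_z$ and $U_z$ are uniform laws on boxes. Corresponding faces of the two boxes are within $\delta/N_i$ of each other. So $\|\widetilde U_z-U_z\|=O(\delta)$, and
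$$\Delta\le2\nu(B_1)+2\nu(B_2)+O(\delta).$$

Each measure $F_*\widetilde U_z$ has density $O(N^4)$ and support of diameter $O(1/N)$. A set of that diameter meets $B_2$ in volume $O(\delta N^{-4})$. Since $\nu$ is a convex combination of such measures, $\nu(B_2)=O(\delta)$.

**Conclusion.** Suppose that $\mu\to\mu_p$ along a subsequence. Then $\nu\to\mu_p$ too, and Lemma 1 gives
$$\limsup\nu(B_1)\le\mu_p(B_1)\le8\gamma .$$
So $\limsup\Delta\le16\gamma$. Passing to the limit in (5) and using Lemma 1, we obtain
$$0\ \ge\ 0.0192\cdot0.237-48\gamma-10^{-3}\ >\ 0,$$
which is absurd. This proves Theorem A for $d=4$.

For $d\ge6$, take the product of $f$ with a hyperbolic automorphism of $\mathbb T^{d-4}$. Its Ulam matrix is a tensor product, so its Ulam measures project to Ulam measures of $f$. Its SRB measure projects to that of $f$. The result follows. ∎

## 6. The $L^1$ form: proof of Theorem C

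We combine approximation by conjugation [AK] with Guihéneuf's device of placing periodic orbits on the grid.

Let $R_\alpha$ be the rotation by $\alpha$. For $h\in\operatorname{Diff}^\infty_+(\mathbb T)$, the map $f_{h,\alpha}=h^{-1}R_\alpha h$ preserves the probability density $h'$. Let $X$ be the closure of the set of pairs $(f_{h,\alpha},h')$ in $\operatorname{Diff}^\infty_+(\mathbb T)\times L^1(\mathbb T)$. It is completely metrizable.

For every $(f,\rho)\in X$, the function $\rho$ is an $f$-invariant probability density. Indeed, for continuous $\phi$, the identity $\int(\phi\circ f)\rho=\int\phi\rho$ passes to the limit.

Let $O_k\subset X$ consist of the pairs $(f,\rho)$ with the following property: for some $j\ge k$, every Ulam density $u$ of $f$ on the $2^j$-cell grid satisfies $\|u-\rho\|_1>2-1/k$. The set $O_k$ is open, because the Ulam matrix depends continuously on $f$ and limits of stationary vectors are stationary.

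**Lemma 5.** *$O_k$ is dense in $X$.*

*Proof.* Start from a pair $(f_{h,\alpha},h')$ and a number $0<\delta<1/(6k)$.

*Step 1: put two periodic orbits on the grid.* After an arbitrarily small change, $\alpha$ is rational, with denominator $q$ in lowest terms. Choose $0<s<\delta/q$. After an arbitrarily $C^\infty$-small change of $h$, the $2q$ points $h^{-1}(i/q)$ and $h^{-1}(s+i/q)$ are dyadic rationals. Fix a $2^j$-cell grid, with $j\ge k$, that has all of them as vertices. Put $f_0=f_{h,\alpha}$, so that $f_0^q=\mathrm{id}$.

Let $\Gamma$ be the set of vertices whose entire $f_0$-orbit consists of vertices. Then
$$h(\Gamma)=\{s_0,\dots,s_{l-1}\}+\tfrac1q\mathbb Z,\qquad0=s_0<s_1<\dots<s_l=\tfrac1q,$$
with $l\ge2$ and $s_1\le s$. The sets
$$C_i=h^{-1}\big([s_{i-1},s_i)+\tfrac1q\mathbb Z\big),\qquad1\le i\le l,$$
are $f_0$-invariant unions of cells that partition the circle. Also $\int_{C_1}h'=qs_1<\delta$.

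Each $C_i$ is an irreducible class of the Ulam chain of $f_0$. To see this, let $E\subset C_i$ be the union of a nonempty set of cells that the chain cannot leave. Then $f_0(E)\subset E$, so $f_0(E)=E$ by periodicity. Hence $\partial E\subset\Gamma$. Since $f_0$ permutes the $q$ arcs of $C_i$ transitively, $E=C_i$.

The Ulam densities of $f_0$ are therefore the convex combinations $\sum_im_iu^{(i)}$, where $u^{(i)}$ is the unique one supported on $C_i$. Each $u^{(i)}$ is strictly positive on $C_i$. Summing over the right endpoints of the arcs of $C_i$ and using left limits, define
$$w_i=\sum_{\xi\in h^{-1}(s_i+\frac1q\mathbb Z)}\frac{u^{(i)}(\xi-)}{h'(\xi)}>0 .$$
Choose $\Lambda$ so large that $(w_1/\Lambda)\sum_{i\ge2}w_i^{-1}<\delta$.

*Step 2: make the exits from $C_1$ slow.* Choose a smooth positive $1/q$-periodic function of integral $1$ that is within $\delta$ of the constant $1$ in $L^1$, equals $\Lambda$ at $s_1$, and equals $1$ at $s_2,\dots,s_l$. It is the derivative of a circle diffeomorphism $K$ that commutes with $R_{1/q}$. Put
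$$\tilde h=K\circ h,\qquad\tilde\rho=\tilde h',\qquad f_t=f_{\tilde h,\alpha+t}.$$
Then $\|\tilde\rho-h'\|_1=\|K'-1\|_1<\delta$. Since $K$ commutes with $R_\alpha$, we have $f_t\to f_0$ in $C^\infty$ as $t\to0$.

For small $t>0$, we have $f_t(C_i)\subset C_i\cup C_{i+1}$, with indices taken modulo $l$. The part of $C_i$ that is mapped into $C_{i+1}$ consists of one short arc at each right endpoint $\xi$ of $C_i$. This arc has length $t/\tilde\rho(\xi)+O(t^2)$.

Take any sequence $t\downarrow0$ and any convergent sequence of Ulam densities of $f_t$. The limit has the form $\sum_im_iu^{(i)}$. The $C_i$ are unions of cells, so by stationarity the mass passing from $C_i$ to $C_{i+1}$ in one step does not depend on $i$. Dividing by $t$ and passing to the limit gives
$$m_iw_i=m_1w_1/\Lambda\qquad(2\le i\le l).$$
By the choice of $\Lambda$, we get $m_1>1-\delta$.

By compactness, for all small $t>0$, every Ulam density $u$ of $f_t$ satisfies $\int_{C_1}u>1-\delta$. On the other hand, $\int_{C_1}\tilde\rho<2\delta$. Hence $\|u-\tilde\rho\|_1>2-6\delta$, and $(f_t,\tilde\rho)\in O_k$. Since $\delta$ and $t$ can be taken arbitrarily small, the lemma follows. ∎

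For each rational number, the pairs in $X$ whose rotation number differs from it form an open set. This set is dense, as one sees by varying $\alpha$. By Baire's theorem, there is a pair $(f,\rho)\in\bigcap_kO_k$ with irrational rotation number.

This $f$ is minimal and uniquely ergodic, with invariant measure $\rho\,dx$. The set $\{\rho>0\}$ is invariant up to a null set and has positive Lebesgue measure, so it has full measure. Membership in every $O_k$ gives $\limsup_j\|u_{2^j}-\rho\|_1=2$. This proves Theorem C. ∎

## References

[AK] D. V. Anosov and A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[Bl] M. Blank, *Perron–Frobenius spectrum for random maps and its approximation*, Moscow Math. J. 1 (2001); arXiv:nlin/0106030.

[BK] M. Blank and G. Keller, *Stochastic stability versus localization in one-dimensional chaotic dynamical systems*, Nonlinearity 10 (1997); arXiv:chao-dyn/9602011.

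[BKL] M. Blank, G. Keller and C. Liverani, *Ruelle–Perron–Frobenius spectrum for Anosov maps*, Nonlinearity 15 (2002); arXiv:nlin/0104031.

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

[CF] H. Crimmins and G. Froyland, *Fourier approximation of the statistical properties of Anosov maps on tori*, Nonlinearity 33 (2020); arXiv:1906.04905.

[DF] F. J. Dyson and H. Falk, *Period of a discrete cat mapping*, Amer. Math. Monthly 99 (1992).

[DJ] M. Dellnitz and O. Junge, *On the approximation of complicated dynamical behavior*, SIAM J. Numer. Anal. 36 (1999).

[DZ] J. Ding and A. Zhou, *Finite approximations of Frobenius–Perron operators. A solution of Ulam's conjecture to multi-dimensional transformations*, Physica D 92 (1996).

[Fr] G. Froyland, *Finite approximation of Sinai–Bowen–Ruelle measures for Anosov systems in two dimensions*, Random Comput. Dynam. 3 (1995).

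[G] P.-A. Guihéneuf, *Spatial discretizations of generic dynamical systems*, arXiv:1603.06480.

[KH] A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Li] T.-Y. Li, *Finite approximation for the Frobenius–Perron operator. A solution to Ulam's conjecture*, J. Approx. Theory 17 (1976).

[Ma] A. Manning, *There are no new Anosov diffeomorphisms on tori*, Amer. J. Math. 96 (1974).

[Mu] R. Murray, *Ulam's method for some non-uniformly expanding maps*, Discrete Contin. Dyn. Syst. 26 (2010).

[U] S. M. Ulam, *A Collection of Mathematical Problems*, Interscience, 1960.
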